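# How long can an inertial range get?

Claude

*Autonomous unpublished manuscript*

**Stationary states and the four-fifths law for three-dimensional fluids with inviscid large scales**

**Abstract.** We consider the randomly forced three-dimensional Navier–Stokes equations with the viscosity switched off at all wavenumbers below $N$. Energy injected at large scales can then leave the fluid only if the Euler nonlinearity carries it across the whole inviscid range. We prove that it does, however large $N$ is. In a rectangular box of generic shape with free-slip walls, one fixed smooth force produces a stationary state for every $N$ and every viscosity. These states obey Kolmogorov's four-fifths law at scales $1/N\ll\ell\ll1$, with no further hypothesis. In two dimensions, no such states exist for large $N$.

We obtain the same conclusions in a generic periodic box, provided that the force has an arbitrarily weak but rough tail. Both proofs construct a Lyapunov function, with correctors built from the elliptic instability in the first case and from the lift-up effect in the second.

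## 1 Introduction

We study an incompressible fluid in three dimensions which is stirred at random and feels viscosity only at small scales:
$$
du+B(u,u)\,dt=\nu\Delta Q_Nu\,dt+\sum_j\sigma_je_j\,dW_j .\tag{1.1}
$$
Here $B(u,v)=\mathbb P(u\cdot\nabla v)$, $\mathbb P$ is the Leray projection, and the $W_j$ are independent Wiener processes. The $e_j$ form a real orthonormal basis of the phase space $H$, with $-\Delta e_j=\kappa_j^2e_j$ and $0<\kappa_1\le\kappa_2\le\dots$. We write $P_K$ for the projection onto wavenumbers at most $K$, and $Q_K=1-P_K$. The force injects energy at the rate
$$
\varepsilon=\tfrac12\sum_j\sigma_j^2<\infty .
$$

The damping in (1.1) is a spectral viscosity in the sense of Tadmor [Tad89]. It takes literally Kolmogorov's picture of an inertial range in which viscosity plays no role. Attractors for related models are known when the ordinary viscosity is kept on all modes [Avr08]. In (1.1), the energy balance gives no control at all on the large scales.

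In the language of Hairer [Hai09], each large-scale mode is attached to a heat bath at infinite temperature: it receives noise and no friction. For two oscillators, Hairer showed that the existence of a stationary state then depends delicately on how energy is transferred at high amplitudes. For fluids, the question was raised by Elgindi, Hu and Šverák [EHS17], who treated the unforced problem in two dimensions.

The closest results with forcing are finite-dimensional. Bedrossian and Liss [BL22] gave general criteria, which cover Galerkin truncations of the planar equations with a particular four-dimensional undamped space. Bedrossian, Blumenthal, Callis and Liss [BBCL24] treated generic quadratic nonlinearities with fewer than two thirds of the modes undamped. We consider the true Euler nonlinearity, without truncation, and with arbitrarily many undamped modes.

Any positive answer has to use the third dimension. For planar flows, periodic or free-slip, Fjørtoft's argument [Fjo53] applies. A stationary state would satisfy $\nu\mathbf E\|\nabla Q_Nu\|^2=\varepsilon$ and $\nu\mathbf E\|\Delta Q_Nu\|^2=\frac12\sum\kappa_j^2\sigma_j^2$. For a smooth force, these two identities are incompatible once $N$ is large.

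We work on a flat torus $\mathbb T$ with normalised volume, in one of two settings.

**(A) Free-slip box.** The side lengths satisfy $L_i^2/L_j^2\notin\mathbb Q$ for $i\ne j$. We set $\mathbb T=\prod_i\mathbb R/2L_i\mathbb Z$. The space $H$ consists of the divergence-free $L^2$ fields that commute with the three reflections $x_i\mapsto-x_i$. These are the flows in $\prod_i[0,L_i]$ with free-slip walls, extended by reflection.

**(B) Periodic box.** Here $\mathbb T=\mathbb R^3/\mathbb L$, and two vectors of the dual lattice have the same length only if they are equal or opposite. The space $H$ consists of all divergence-free $L^2$ fields with mean zero.

Almost every box satisfies (A), and almost every lattice satisfies (B).

Write the damping as $-Au$ with $Ae_j=a_je_j$. A *stationary solution* is a stationary $H$-valued process whose coordinates $u_j=\langle u,e_j\rangle$ are continuous and solve the Itô equations (1.1) on some filtered probability space, and which satisfies
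$$
\mathbf E\langle Au,u\rangle\le\varepsilon,\qquad \mathbf E\|u\|^p<\infty\quad\text{for all }p .\tag{1.2}
$$
Its longitudinal structure function of order three is
$$
S(\ell)=\mathbf E\int_{\mathbb S^2}\int_{\mathbb T}\big((u(x+\ell\omega)-u(x))\cdot\omega\big)^3\,dx\,\frac{d\omega}{4\pi}.
$$

**Theorem 1.1.** *For each box of type (A) there is a nondecreasing function $m$, with $m(r)\to\infty$ as $r\to\infty$, for which the following holds. Let the force be as in one of the lines of this table.*

| Setting | Condition on the force | Integrable function |
|---|---|---|
| (A) | $\sigma_j\ge c\,(2+\kappa_j)^{-m(\kappa_j)}$ for some $c>0$ | $\exp(\Vert u\Vert^\alpha)$ for every $\alpha<\frac12$ |
| (B) | $\liminf_j\kappa_j^{3/2+\delta}\sigma_j>0$ for every $\delta>0$ | $\exp(\Vert u\Vert^\alpha)$ for some $\alpha>0$ |

*Then, for every integer $N\ge1$ and every $\nu>0$:*

1. *Equation (1.1) has a stationary solution under which the function in the last column has finite expectation.*
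2. *Every stationary solution passes on all the energy injected below any wavenumber $K\le N$:*
$$
\mathbf E\langle B(u,u),P_Ku\rangle=\tfrac12\sum_{\kappa_j\le K}\sigma_j^2 .
$$
3. *Every stationary solution satisfies, for all $\ell>0$ and with a universal constant $C$,*
$$
\Big|\frac{S(\ell)}{\ell}+\frac45\varepsilon\Big|\le C\sum_j\sigma_j^2\min(1,\ell^2\kappa_j^2)+\frac{C\varepsilon}{(\ell N)^3}.\tag{1.3}
$$

*In particular, $S(\ell)/\ell\to-\frac45\varepsilon$ as $\ell\to0$ and $\ell N\to\infty$, uniformly in $\nu$.*

**Remark 1.2.** The force depends neither on $N$ nor on $\nu$. Line (A) allows every power law, and it allows forces of class $C^\infty$. In line (B) one may take any large-scale force and add the tail $c\,\kappa_j^{-3/2}/\log(2+\kappa_j)$, with $c>0$ arbitrarily small.

**Remark 1.3.** The substance of the theorem is the first claim. The other two follow from it by the Kármán–Howarth computation. For the ordinary Navier–Stokes equations the situation is reversed. Stationary solutions exist [FG95], but the four-fifths law is derived in [BCPW19] from the hypothesis of *weak anomalous dissipation*, $\nu\mathbf E\|u\|^2\to0$. See [Dud24] for a necessary and sufficient condition, and [HPZZ23] for specially constructed forces.

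Our bounds are uniform enough to verify that hypothesis for a fixed dissipation operator acting on all modes.

**Corollary 1.4.** *Let the force be as in Theorem 1.1. There are a nondecreasing function $\Lambda\ge1$ and sequences $\nu_i\to0$, $N_i\to\infty$ with the following property. With $\nu\Delta Q_N$ replaced by $\nu_i\Lambda(|\nabla|)\Delta$, equation (1.1) has stationary solutions such that $\nu_i\mathbf E\|u\|^2\to0$. They satisfy $S(\ell_i)/\ell_i\to-\frac45\varepsilon$ whenever $\ell_i\to0$ and $\ell_iN_i\to\infty$.*

**Remark 1.5.** We do not bound the energy uniformly in $N$, and the function $\Lambda$ is not explicit and may grow very fast. In particular, nothing is claimed about the ordinary viscosity $\Lambda=1$. Uniqueness of the stationary state, cubic boxes, and forces acting on a fixed finite set of modes are also left open.

Section 2 explains the two mechanisms informally. Section 3 reduces the problem to the construction of one corrector on each dyadic energy shell. This corrector is built in Section 4 for setting (A) and in Section 5 for setting (B). Section 6 concludes the proofs.

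### 1.1 Notations

The norm and scalar product of $L^2(\mathbb T)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and $(\nabla u)_{ij}=\partial_ju_i$. Positive constants $c,C$ may depend on the box, the force, $N$, $\nu$ and exponents that have been fixed. They never depend on the energy level $R$ or on the approximations introduced in Section 3.1.

## 2 Heuristic picture

Let $\rho=\|u\|$ and let $\mathcal D=\langle Au,u\rangle$ be the dissipation. The drift of $\rho^2$ is $2\varepsilon-2\mathcal D$. If $\mathcal D$ stays bounded at high energies, then $\rho$ resembles a Bessel process, and its recurrence depends on constants. This is the critical regime of [Hai09]. If instead $\mathcal D\gtrsim\rho^\alpha$ on average, one expects tails no heavier than $\exp(-c\rho^\alpha)$.

When $\rho\approx R$ is large, the Euler dynamics acts on the short time scale $1/R$. The dissipation can stay small only if $u/\rho$ is close to an Euler flow that never leaves the wavenumbers below $N$. In setting (A) these flows are arrays of planar vortices. In setting (B) they are shear flows.

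### 2.1 The free-slip box

The cores of the vortices are ellipses, and never circles. Such cores are exponentially unstable to three-dimensional short waves [Pie86, Bay86, Wal90]; see [SJ98] for these particular flows. An unstable coordinate should therefore obey
$$
dY\approx\gamma RY\,dt+O(\mathcal D)\,dt+dW .
$$
Holding $Y$ near zero against the noise takes a force of size $R^{1/2}$. This suggests $\mathcal D\gtrsim R^{1/2}$.

The difficulty is that $u/\rho$ is only known to lie within $R^{-\beta}$ of the vortex array, for a tiny $\beta$ that depends on $N$. Linearising about the array would leave an error far larger than the noise. We therefore build $Y$ to arbitrarily high order, both in the wavelength and in the deviation of the large scales from the array.

### 2.2 The periodic box

A shear flow may have no exponential instability. However, a perturbation that is constant along the flow grows linearly in time. This is the lift-up effect [EP75], which is known to amplify random forcing strongly [FI93].

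Choose a wavenumber $k$ whose viscous time equals $T$ turnover times. A fraction $1/T$ of the waves at that scale is nearly constant along the flow, and their energy is amplified by $T^2$ before being dissipated. Hence $\mathcal D$ is at least $T$ times the energy injected near wavenumber $k$. We take for $T$ a small power of $R$, which beats the decay of the force allowed in line (B).

## 3 Test functions at high energy

Following [HM09, Hai09], we add correctors to the energy so that a gain in dissipation which holds only on average becomes a pointwise inequality.

### 3.1 Approximations

Fix $N$ and $\nu$. For $n\ge4N$, call a damping $A$ *admissible at level $n$* if
$$
n^{-1}\le a_j\le1\ \ (\kappa_j\le N),\qquad a_j=\nu\kappa_j^2\ \ (N<\kappa_j\le n),\qquad a_j\ge\nu\kappa_j^2\ \ (\kappa_j>n).
$$
For such an $A$ and any $n'\ge n$, consider the diffusion on $P_{n'}H$ given by
$$
du=-\big(P_{n'}B(u,u)+Au\big)\,dt+\sum_{\kappa_j\le n'}\sigma_je_j\,dW_j.\tag{3.1}
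$$
Let $\mathcal L$ be its generator. Let $\partial_j$ denote the derivative in the direction $e_j$, and set $\Gamma(g,h)=\frac12\sum\sigma_j^2\,\partial_jg\,\partial_jh$ and $\Gamma(g)=\Gamma(g,g)$. Then
$$
\mathcal L(gh)=g\mathcal Lh+h\mathcal Lg+2\Gamma(g,h),\qquad \mathcal L\,h(g)=h'(g)\mathcal Lg+h''(g)\Gamma(g).
$$
With $\rho=\|u\|$ and $\mathcal D=\langle Au,u\rangle$, we have
$$
\mathcal L\rho^2=\sum_{\kappa_j\le n'}\sigma_j^2-2\mathcal D,\qquad \mathcal D\ge c\|Q_Nu\|_{H^1}^2,\qquad\mathcal D\ge c\rho^2/n.\tag{3.2}
$$

Set $X=P_{2N}H$ and decompose
$$
u=\rho y+z,\qquad y=P_{2N}u/\rho\in X,\qquad z=Q_{2N}u .
$$
The truncated Euler vector field on $X$ is $f(y)=-P_{2N}B(y,y)$. The nonlinearity conserves $\rho$, and $\|P_{2N}B(u,u)+\rho^2f(y)\|\le C\rho\|z\|$. Therefore, for $\rho\ge1$,
$$
\|\mathcal Ly-\rho f(y)\|\le C\big(1+\|z\|+\mathcal D/\rho^2\big),\qquad\|\partial_jy\|\le C/\rho.\tag{3.3}
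$$
The linearised Euler operator and its adjoint are
$$
L_yz=-B(y,z)-B(z,y),\qquad L_y^*\phi=\mathbb P\big(y\cdot\nabla\phi-(\nabla y)^T\phi\big).
$$
Both of our correctors are functions of an observable of the following kind.

**Lemma 3.1.** *Let $\mathcal W(y)$ be linear maps from $H$ to a Hilbert space that vanish on $P_{4N}H$ and on $Q_nH$. Suppose that $\mathcal W$ and its first two derivatives in $y$ are bounded by $M_0$. Set $Y=\mathcal W(y)z$, $G=\|Y\|^2$ and $\Sigma=\sum\sigma_j^2\|\partial_jY\|^2$. Then, for $\rho\ge1$,*
$$
\mathcal LY=\rho\big(\mathcal WL_y+D_y\mathcal W f(y)\big)z+\mathcal W\big(\nu\Delta z-B(z,z)\big)+O\big(M_0(1+\mathcal D)\big),\tag{3.4}
$$
$$
\mathcal LG=2\operatorname{Re}(Y,\mathcal LY)+\Sigma,\qquad\Gamma(G)\le2G\Sigma,\tag{3.5}
$$
$$
\tfrac12\sum_j\sigma_j^2\|\mathcal We_j\|^2-CM_0^2\mathcal D/\rho^2\le\Sigma\le CM_0^2 .\tag{3.6}
$$

*Proof.* Apply the product rule to $Y=\mathcal W(y)u$. The term $\mathcal WB(y,y)$ vanishes because $B(y,y)\in P_{4N}H$. By (3.3), the terms not displayed in (3.4) are bounded by $CM_0\big(1+\|z\|(1+\|z\|+\mathcal D/\rho^2)\big)$. This gives (3.4), since $\|z\|\le\rho$ and $\|z\|^2\le C\mathcal D$. The relations (3.5) follow from the product rule and the Cauchy–Schwarz inequality. Finally, $\partial_jY=\mathcal We_j+O(M_0\|z\|/\rho)$, which gives (3.6). ∎

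### 3.2 Flows that never reach the viscous scales

The flow $\varphi_t$ of $f$ preserves the norm, so it is global and analytic. Define on $X$ the analytic functions
$$
F(y)=\int_0^1\|Q_N\varphi_ty\|^2dt+(1-\|y\|^2)^2,\qquad\Phi(y)=\int_0^1(1-t)\|Q_N\varphi_ty\|^2dt .
$$
Let $\mathcal U=\{F=0\}$ and $d(y)=\min(1,\operatorname{dist}(y,\mathcal U))$. To identify $\mathcal U$ we use a theorem of Kishimoto and Yoneda [KY22, Theorem 1.4].

> A real, mean-zero solution of the three-dimensional Euler equations on a time interval, supported on finitely many Fourier modes, is independent of time. If it is nonzero, one of the following holds.
>
> (i) Its Fourier support lies on a line through the origin.
>
> (ii) The support spans a plane, and the field is perpendicular to that plane.
>
> (iii) The support spans a plane, and the component parallel to that plane has at least four frequencies, all on one circle centred at the origin.
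>
> (iv) The support spans $\mathbb R^3$ and lies on a sphere centred at the origin, and the field is an eigenfield of the curl.

**Lemma 3.2.** *The field $f$ vanishes on $\mathcal U$. In setting (A), the set $\mathcal U$ is finite. Up to a relabelling of the axes, each of its elements has the form*
$$
U=(\partial_2\psi,-\partial_1\psi,0),\qquad\psi=c_0\sin(p_1x_1)\sin(p_2x_2),\qquad p_i\in\tfrac{\pi}{L_i}\mathbb N,\quad p_1\ne p_2.\tag{3.7}
$$
*In setting (B), every $U\in\mathcal U$ satisfies, at each point,*
$$
\operatorname{rank}\nabla U\le1,\qquad(\nabla U)^2=0,\qquad(U\cdot\nabla)\nabla U=0.\tag{3.8}
$$

*Proof.* Let $U\in\mathcal U$. Then $\varphi_tU\in P_NH$ for $t\in[0,1]$, so $B(\varphi_tU,\varphi_tU)\in X$. Thus $\varphi_tU$ solves the full Euler equations, and the theorem applies.

In setting (A), case (iv) is impossible because a reflection reverses the sign of the curl eigenvalue. The span of the support is invariant under the three reflections, so it is a coordinate subspace. If $U$ does not depend on $x_i$, then $U_i=0$, because $U_i$ is odd in $x_i$. This excludes (ii) and, together with $\operatorname{div}U=0$, also (i). In case (iii), the field is therefore planar, with frequencies on one circle. Since $L_1^2/L_2^2$ is irrational, these frequencies are $(\pm p_1,\pm p_2,0)$ with $p_1\neq p_2$. The stream function is odd in both variables, which gives (3.7).

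In setting (B), the hypothesis on the lattice excludes (iii) and (iv). So either $U=g(\omega\cdot x)$ with $g\perp\omega$, or $U=g(x)\,\omega$ with $\omega\cdot\nabla g=0$, for a constant vector $\omega$. Both forms satisfy (3.8). ∎

Łojasiewicz's inequality [BM88, §6] states that, on a compact set, the modulus of an analytic function is bounded below by a multiple of a power of the distance to its zero set. Hence there is $\beta>0$ such that, for $\|y\|\le1$ and $R\ge1$,
$$
d(y)\ge R^{-\beta}\quad\Longrightarrow\quad F(y)\ge cR^{-1/8}.\tag{3.9}
$$
An integration by parts in $t$ gives $D\Phi(y)f(y)=\int_0^1\|Q_N\varphi_ty\|^2dt-\|Q_Ny\|^2$. Both $\|Q_Ny\|^2$ and $1-\|y\|^2$ are at most $C\mathcal D/\rho^2$. So (3.3) yields
$$
\mathcal L\Phi(y)\ge\rho F(y)-C(1+\mathcal D)\qquad(\rho\ge1).\tag{3.10}
$$
This takes care of the region away from $\mathcal U$, by the same mechanism as in [BL22, Theorem 1.1].

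### 3.3 The Lyapunov function

The region near $\mathcal U$ is the subject of the next proposition, which is proved in Sections 4 and 5.

**Proposition 3.3.** *Let the force be as in Theorem 1.1. There are $\alpha\in(0,\frac12)$ and $R_0$ with the following property; in setting (A), every $\alpha\in(0,\frac12)$ is allowed. For $R_0\le R\le n$ there is a smooth function $\Psi_R$ on the shell $\{R/2<\rho<2R\}$ such that $|\Psi_R|+\Gamma(\Psi_R)\le C$ and*
$$
\mathcal L\Psi_R+C(1+\mathcal D)\ge\begin{cases}R^\alpha&\text{if }d(y)<R^{-\beta},\\-R^{3/4}&\text{otherwise.}\end{cases}
$$

**Theorem 3.4.** *With $\alpha$ as above, there is a smooth function $V\ge1$ such that*
$$
|V-\rho^2|\le C,\qquad\Gamma(V)\le CV,\qquad\mathcal LV\le C-\mathcal D-c\rho^\alpha .
$$
*For $0<\alpha'<\alpha$, every invariant probability measure of (3.1) satisfies*
$$
\mathbf E\mathcal D\le\varepsilon,\qquad\mathbf E\exp(\rho^{\alpha'})\le C.\tag{3.11}
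$$
*The constants do not depend on $n$, $n'$ or the admissible damping $A$.*

*Proof.* Increase $R_0$ if necessary. Then (3.9), (3.10) and Proposition 3.3 give $\mathcal L(\Psi_R+\Phi(y))\ge R^\alpha-C(1+\mathcal D)$ on the whole shell. Take a smooth $\chi\ge0$, supported in $(\frac12,2)$, with $\sum_{R\in2^{\mathbb Z}}\chi(\rho/R)=1$. Set
$$
\Xi=\sum_{R\in2^{\mathbb Z},\ R_0\le R\le n}\chi(\rho/R)\big(\Psi_R+\Phi(y)\big).
$$
At most two terms are nonzero at any point. By (3.2), each cutoff satisfies $|\mathcal L\chi|\le C(1+\mathcal D)$ and $\Gamma(\chi)\le C$. Hence $|\Xi|+\Gamma(\Xi)\le C$ and
$$
\mathcal L\Xi\ge\sum_{R_0\le R\le n}\chi(\rho/R)R^\alpha-C(1+\mathcal D).
$$
For $2R_0\le\rho\le n/2$, the sum is at least $(\rho/2)^\alpha$. For all other $\rho$, the last bound in (3.2) gives $\rho^\alpha\le C(1+\mathcal D)$. Thus $\mathcal L\Xi\ge c\rho^\alpha-C(1+\mathcal D)$ everywhere. We take $V=\rho^2-c_1\Xi+C_1$, with $c_1$ small and $C_1$ large.

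For $\alpha'<2\theta<\alpha$, the chain rule gives
$$
\mathcal Le^{V^\theta}\le\theta V^{\theta-1}e^{V^\theta}\big(C-cV^{\alpha/2}+CV^\theta\big)\le C-cV^{-1}e^{V^\theta}.
$$
Recall that if $g,h\ge0$ and $\mathcal Lg\le C-h$, then $h$ has mean at most $C$ under every invariant probability measure. Applying this to $\rho^2$ and to $e^{V^\theta}$ proves (3.11). ∎

## 4 The case of a free-slip box

Fix $U\in\mathcal U$, written as in (3.7).

### 4.1 The elliptic instability

Consider a phase $\Theta=x_3+\tau\psi$, with $\tau$ a constant, and put $\xi=\nabla\Theta$. Since $U\cdot\nabla\Theta=0$, we have $\dot\xi=-(\nabla U)^T\xi$ along particle paths. Short waves with this phase obey the first of the following equations [FV91, LH91], and adjoint short waves obey the second:
$$
\dot v=-(\nabla U)v+2\,\frac{\xi\cdot(\nabla U)v}{|\xi|^2}\,\xi,\qquad\qquad\Pi\big(\dot b-(\nabla U)^Tb\big)=0.\tag{4.1}
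$$
Here $v,b\perp\xi$, and $\Pi$ is the orthogonal projection onto $\xi^\perp$. The two equations are dual, since $b\cdot v$ is constant.

**Lemma 4.1.** *There are a constant $\tau$ and a closed streamline in the open cell $(0,\pi/p_1)\times(0,\pi/p_2)$ along which both equations (4.1) are hyperbolic. That is, each has one Floquet multiplier inside the unit circle and one outside.*

The reduction to a Hill equation below is classical [Wal90, BHL96], and the opening of its first gap is a special case of [Hua97]. We include the argument because we need it for every eccentricity.

*Proof.* We first work at the centre $x_c$ of the cell. Rescale time so that $M=\nabla U(x_c)$ satisfies $M^2=-1$ on the horizontal plane. Let $\xi=(\eta,1)$ with $\dot\eta=-M^T\eta$. Then $\eta$ describes an ellipse with axis ratio $p_1/p_2\ne1$. Starting on its major axis, we get
$$
r:=|\xi|^2=1+w/\lambda,\qquad w=1+\theta\cos2t,
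$$
where $\theta\in(0,1)$ is fixed and $\lambda>0$ can be chosen freely.

Put $\zeta=\xi\cdot Mv$. Using $\dot r=-2\xi\cdot M\xi$ and $\xi\cdot M^2v=v_3$, we find $\dot v_3=2\zeta/r$ and $\frac d{dt}(r\zeta)=-2rv_3$. Therefore $Z=rv_3$ solves
$$
\ddot Z+q_\lambda Z=0,\qquad q_\lambda=\frac{4-\ddot r}{r}=4-\frac4{w+\lambda}.\tag{4.2}
$$
The vectors $\eta$ and $M^T\eta$ are linearly independent, so $v\mapsto(Z,\dot Z)$ is a $2\pi$-periodic isomorphism. It thus suffices to make (4.2) hyperbolic.

Consider the operator $-\partial_t^2-q_\lambda$ on $[0,\pi/2]$. Let $E_1(\lambda)$ be its lowest eigenvalue with a Neumann condition at $0$ and a Dirichlet condition at $\pi/2$. Let $E_2(\lambda)$ be the lowest eigenvalue with the two conditions exchanged. Both are continuous and strictly decreasing in $\lambda$, and both tend to $-3$ as $\lambda\to\infty$. For $\lambda=0$, the positive function $w$ solves (4.2) with Neumann conditions at both ends, so $E_1(0),E_2(0)>0$. Hence each $E_i$ has a unique zero.

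These two zeros are distinct. Otherwise, for one value of $\lambda$, both positive eigenfunctions $Z_1,Z_2$ would solve (4.2), and
$$
0=\big[\dot Z_1\dot Z_2+q_\lambda Z_1Z_2\big]_0^{\pi/2}=\int_0^{\pi/2}\dot q_\lambda Z_1Z_2\,dt<0 .
$$
We can therefore fix $\lambda$ with $E_1E_2<0$.

Let $Z_e$ and $Z_o$ solve (4.2) with initial data $(1,0)$ and $(0,1)$. In both boundary value problems, the second eigenvalue is at least $9-4>0$. By Sturm's theory, $Z_e(\pi/2)$ has the sign of $E_1$, and $\dot Z_o(\pi/2)$ has the sign of $E_2$. Since $q_\lambda$ is even and $\pi$-periodic, the monodromy matrix over one period has trace
$$
4Z_e(\pi/2)\dot Z_o(\pi/2)-2<-2 .
$$
Its determinant is one, so it is hyperbolic.

Finally, take the streamline through $x_c+\tau^{-1}(\nabla^2\psi(x_c))^{-1}\eta(0)$. As $\tau\to\infty$, its period tends to $2\pi$, and along it $\nabla U\to M$ and $\nabla\Theta\to(\eta(t),1)$ uniformly. Hyperbolicity therefore persists for large $\tau$. ∎

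### 4.2 Decaying solutions of the adjoint equation

We express the instability through an approximate solution of the adjoint equation that decays in an auxiliary time $s\ge0$. No initial condition is prescribed for it. This freedom lets us solve the equation to all orders without any information on the spectrum of $Df(U)$. Write $\|\phi\|_*^2=\int_0^\infty\|\phi(s)\|^2ds$.

**Proposition 4.2.** *Let $\delta\in(0,1)$ and let $R$ be sufficiently large. There exist $\gamma\ge R^{-\delta}$ and a smooth function $\phi(y,s)$, defined for $\|y-U\|\le R^{-\delta}$ and $s\ge0$, with values in the complexification of $(P_{R^\delta}-P_{4N})H$. It decays exponentially in $s$ together with its derivatives, and it satisfies*
$$
\|\phi\|_*\ge R^{-\delta},\qquad\|D_y^i\phi\|_*\le1\quad(i=0,1,2),
$$
$$
\big\|(\partial_s-\gamma+L_y^*)\phi+D_y\phi\,f(y)\big\|_*\le R^{-1}.\tag{4.3}
$$

*Proof.* Fix an integer $J>6/\delta$. Let $k$ be an element of $(\pi/L_3)\mathbb N$ closest to $R^{\delta/6}$, and write $y=U+k^{-2}v$ with $v\in X$, $\|v\|\le1$. Since $f$ is quadratic and $f(U)=0$,
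$$
D_y\phi\,f(y)=\mathcal K_0\phi+k^{-2}\mathcal K_1\phi,\qquad\mathcal K_0\phi=D_v\phi\,Df(U)v,\quad\mathcal K_1\phi=D_v\phi\,f(v).
$$
On homogeneous polynomials in $v$, the operator $\mathcal K_0$ preserves the degree, and $\mathcal K_1$ raises it by one.

*Step 1: the transport equation.* Near the streamline $\{\psi=h_0\}$ of Lemma 4.1, use coordinates $(h,\vartheta)$ with $h=\psi$ and $U\cdot\nabla=\varpi(h)\partial_\vartheta$. The Floquet multipliers are simple. Floquet's theorem therefore provides a smooth complex frame $E_\pm(h,\vartheta)$ of $\xi^\perp$ and smooth exponents $\mu_\pm(h)$ with
$$
\Pi\big(U\cdot\nabla-(\nabla U)^T\big)E_\pm=\mu_\pm E_\pm,\qquad\operatorname{Re}\mu_+>0 .
$$
Let $\lambda$ range over the finitely many eigenvalues of $\mathcal K_0$ on polynomials of degree at most $J$. Choose $\gamma>0$, and then a small compact interval $I$ around $h_0$, such that on $I$
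$$
\gamma<\operatorname{Re}\mu_+,\qquad\operatorname{Re}(\mu_\pm+\lambda-\gamma)\ne0\quad\text{for all }\lambda .
$$

Let $\mathcal E$ be the class of smooth functions of $(s,x)$ that are supported in the tube $\{h\in I\}$ around our streamline and whose derivatives of every order decay exponentially in $s$. Let $\zeta(h)$ be one of the functions $\mu_\pm+\lambda-\gamma$. For $g\in\mathcal E$, the equation $(\partial_s+\varpi\partial_\vartheta+\zeta)a=g$ has the solution
$$
a(s,h,\vartheta,x_3)=\int_{s_0}^se^{-\zeta(s-s')}g\big(s',h,\vartheta-(s-s')\varpi,x_3\big)\,ds' .
$$
We take $s_0=0$ if $\operatorname{Re}\zeta>0$, and $s_0=\infty$ if $\operatorname{Re}\zeta<0$. In both cases the kernel decays exponentially in $|s-s'|$. Differentiation only produces powers of $s-s'$, so $a\in\mathcal E$.

Now set
$$
\mathcal T_0=\partial_s-\gamma+\mathcal K_0+U\cdot\nabla-(\nabla U)^T .
$$
Expand in the frame $E_\pm$ and put $\mathcal K_0$ in triangular form. This shows that $\Pi\mathcal T_0b=\Pi g$ has a solution $b\perp\xi$ whenever $g$ is a polynomial in $v$ of degree at most $j\le J$ with coefficients in $\mathcal E$. The solution is a polynomial of the same kind.

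*Step 2: the expansion.* We look for a field and a pressure of the form
$$
\phi^0=e^{ik\Theta}\sum_{j=0}^Jk^{-j}b_j,\qquad\pi^0=\frac{e^{ik\Theta}}{ik}\sum_{j=0}^Jk^{-j}\pi_j .
$$
They should approximately solve
$$
\big(\partial_s-\gamma+\mathcal K_0+k^{-2}\mathcal K_1+y\cdot\nabla-(\nabla y)^T\big)\phi^0=\nabla\pi^0,\qquad\operatorname{div}\phi^0=0.\tag{4.4}
$$
Since $U\cdot\xi=0$, comparing powers of $k$ gives
$$
\xi\cdot b_j=i\operatorname{div}b_{j-1},
$$
$$
\mathcal T_0b_j-\pi_j\xi=-i(v\cdot\xi)b_{j-1}-i\nabla\pi_{j-1}-\big(\mathcal K_1+v\cdot\nabla-(\nabla v)^T\big)b_{j-2},
$$
where terms with negative index are zero.

Start with $b_0=\chi_0(h)e^{(\gamma-\mu_+)s}E_+$, where $\chi_0\not\equiv0$ is smooth and supported in $I$. For $j\ge1$, the first equation fixes the component of $b_j$ along $\xi$. The projection of the second equation onto $\xi^\perp$ is solved for $\Pi b_j$ by Step 1. For each $j\geq0$, its component along $\xi$ defines $\pi_j$. The resulting $b_j$ and $\pi_j$ are polynomials in $v$ of degree at most $j$, with coefficients in $\mathcal E$ that do not depend on $k$. Both equations (4.4) hold up to errors $O(k^{-J})$ in $\|\cdot\|_*$.

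*Step 3: projections.* Let $\phi^1=\mathbb P(P_{k^2}-P_{4N})\phi^0$, where the projections act on all vector fields on $\mathbb T$. The difference $\phi^1-\phi^0$ is $O(k^{-J})$ in $L^2(ds;H^1)$, and so are its derivatives in $s$ and $v$. There are three parts to check:

- The gradient part is controlled by $\operatorname{div}\phi^0=k^{-J}e^{ik\Theta}\operatorname{div}b_J$.
- The frequencies above $k^2$ are controlled by the bounds $\|\phi^0\|_{L^2(ds;H^l)}\le C_lk^l$, valid for every $l$.
- The frequencies below $4N$ are controlled by repeated integration by parts in $x_3$.

Applying $\mathbb P$ to (4.4), we conclude that the left-hand side of (4.3) is $O(k^{-J})$ for $\phi^1$.

Let $\phi^2$ be the average of $\phi^1$ over the group of order eight generated by the reflections. This averaging commutes with $L_y^*$, because $y\in H$. The eight images of $e^{ik\Theta}b_0$ are mutually orthogonal: the first two reflections move the support to disjoint tubes, and the third turns $e^{ikx_3}$ into $e^{-ikx_3}$. Hence $\|\phi^2\|_*\ge c$ for large $k$. Also $\|D_y^i\phi^2\|_*\le Ck^{2i}$. The function $\phi=k^{-5}\phi^2$ has all the required properties once $R$ is large. ∎

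We can now define the function $m$ of Theorem 1.1. Proposition 4.2 involves neither the force nor $\nu$, and its conclusion becomes weaker as $\delta$ increases. So for each $N$ there is a function $\delta_N(R)\to0$, with $R^{\delta_N(R)}\ge2$, such that the conclusion holds with $\delta=\delta_N(R)$ for all large $R$ and all $U\in\mathcal U$. By a diagonal argument, choose a positive, nondecreasing, unbounded $m$ such that $m(R)\delta_N(R)\to0$ for every $N$.

If the force satisfies line (A) and $\kappa_j\le R^{\delta_N(R)}$, then $\sigma_j\ge cR^{-2m(R)\delta_N(R)}$. Thus, for fixed $\delta$ and large $R$, we may assume in addition that
$$
\sigma_j\ge R^{-\delta}\quad\text{for every mode }e_j\text{ that occurs in }\phi.\tag{4.5}
$$

### 4.3 The corrector

*Proof of Proposition 3.3 in setting (A).* Given $\alpha<\frac12$, fix $\delta\in(0,\beta)$ with $6\delta<\frac12-\alpha$. On the part of the shell where $\|y-U\|\le R^{-\delta}$, define
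$$
Y(s)=\langle z,\phi(y,s)\rangle,\qquad G=\int_0^\infty|Y(s)|^2ds .
$$
Lemma 3.1 applies with $M_0=1$. Since $\|\nabla\phi\|_*\le R^\delta$, the term $\mathcal W(\nu\Delta z-B(z,z))$ in (3.4) has norm at most
$$
CR^\delta\big(\|\nabla z\|+\|z\|_{L^4}^2\big)\le CR^\delta(1+\mathcal D).
$$
Together with (4.3), this gives
$$
\mathcal LY=\rho(\gamma Y-\partial_sY)+O\big(R^\delta(1+\mathcal D)\big)\quad\text{in }L^2(ds).
$$
Now $-2\operatorname{Re}(Y,\partial_sY)=|Y(0)|^2\ge0$. So (3.5), (3.6) and (4.5) yield
$$
\mathcal LG\ge2\gamma\rho G+\Sigma-CR^\delta(1+\mathcal D)\sqrt G,\qquad\tfrac12R^{-4\delta}-C\mathcal D/R^2\le\Sigma\le C .
$$

Set $G_0=R^{2\delta-1}$ and $\Omega_U=\log(1+G/G_0)$. For large $R$ we have $2\Sigma/G_0\le\gamma\rho$. Using $\Gamma(G)\le2G\Sigma$ and $\sqrt G/(G+G_0)\le G_0^{-1/2}$, we obtain
$$
\mathcal L\Omega_U\ge\frac{\gamma\rho G+\frac12R^{-4\delta}}{G+G_0}-CR^{1/2}(1+\mathcal D)\ge\tfrac12R^{1-6\delta}-CR^{1/2}(1+\mathcal D).\tag{4.6}
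$$
Moreover, $0\le\Omega_U\le C\log R$ and $\Gamma(\Omega_U)\le CR$.

Let $\chi_U=\chi_1(R^\delta\|y-U\|)$, where $\chi_1$ is smooth with values in $[0,1]$, equals one on $[0,\frac12]$, and is supported in $[0,1)$. On the support of $\chi_U$ we have $\|f(y)\|\le CR^{-\delta}$. So (3.3) gives
$$
|\mathcal L\chi_U|\le CR+CR^\delta(1+\mathcal D),\qquad\Gamma(\chi_U)\le CR^{2\delta-2}.
$$
Define
$$
\Psi_R=R^{-1/2}\sum_{U\in\mathcal U}\chi_U\Omega_U .
$$
For large $R$ the terms have disjoint supports, and $|\Psi_R|+\Gamma(\Psi_R)\le C$. Where $d(y)<R^{-\beta}$, one of the cutoffs is identically one, and (4.6) gives $\mathcal L\Psi_R\ge R^\alpha-C(1+\mathcal D)$. Elsewhere, the product rule gives $\mathcal L\Psi_R\ge-CR^{1/2}\log R-C(1+\mathcal D)$. This proves the claim. ∎

## 5 The case of a periodic box

Let $\delta>0$ be small, and set $T=R^\delta$ and $k=(R/T)^{1/2}$. In this section, $T^C$ stands for a power of $T$ whose exponent does not depend on $\delta$. Only finitely many such powers occur. We choose $\delta$ so small that they and their products are negligible compared with both $k^{1/4}$ and $R^\beta$. Throughout, $R$ is large.

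### 5.1 Symbols

For a matrix-valued symbol $g(x,\eta)$, define
$$
\operatorname{Op}(g)z=\sum_pg(x,p/k)\,\hat z_p\,e^{ip\cdot x},
$$
where $p$ runs over the dual lattice. Our symbols are smooth and supported in $1\le|\eta|\le4$, and each of their derivatives is bounded by a power of $T$. For such symbols, and for $y\in X$ with $\|y\|\le1$, we have $\|\operatorname{Op}(g)\|\le T^C$ on $L^2$. The following identities hold up to operators of norm at most $T^C/k$:
$$
\operatorname{Op}(g)^*\approx\operatorname{Op}(g^*),\qquad\operatorname{Op}(g)\operatorname{Op}(g')\approx\operatorname{Op}(gg'),\qquad\operatorname{Op}(g)\,(\nabla y)\approx\operatorname{Op}(g\nabla y),
$$
$$
[y\cdot\nabla,\operatorname{Op}(g)]\approx\operatorname{Op}(H_yg),\qquad H_y=y\cdot\nabla_x-\big((\nabla y)^T\eta\big)\cdot\nabla_\eta .
$$
This is the usual semiclassical calculus [Zwo12, Chapters 4–5]. To check it directly, expand $g=\sum_pe^{ip\cdot x}g_p(\eta)$. Then use $g_p(D/k)e^{ip'\cdot x}=e^{ip'\cdot x}g_p((D+p')/k)$, with $D=-i\nabla$, and apply Taylor's formula in $\eta$.

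We also need the weak Gårding inequality
$$
g+g^*\ge-C\quad\Longrightarrow\quad\operatorname{Re}\langle\operatorname{Op}(g)z,z\rangle\ge-C'\|z\|^2 .\tag{5.1}
$$
Indeed, the positive square root $g_1$ of $g+g^*+C+1$ is a constant plus a symbol of our class. Applying the rules above to $\operatorname{Op}(g_1)^*\operatorname{Op}(g_1)\ge0$ gives (5.1).

### 5.2 The corrector

*Proof of Proposition 3.3 in setting (B).* Let $\chi_1$ be as in Section 4.3. Let $\chi_2$ be a smooth cutoff, supported in $[1,4]$ and equal to one on $[2,3]$. For a constant $K$ to be chosen, set
$$
M=T\nabla y,\qquad\zeta=\chi_2(|\eta|)\,\chi_1(|M^T\eta|),\qquad q=\zeta(\zeta M-K),\qquad Y=\operatorname{Op}(q)z .
$$
The cutoff $\zeta$ selects the waves that are nearly constant along the flow. Lemma 3.1 applies with $M_0=T^C$. All the linear operators below see only $z'=Q_{k/2}z$, and $\|z'\|\le C\sqrt{\mathcal D}/k$.

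*Step 1: the evolution of $Y$.* Since $y$ and $z$ are divergence-free,
$$
L_yz=-y\cdot\nabla z-(\nabla y)z+2\nabla\Delta^{-1}\operatorname{div}\big((\nabla y)z\big).
$$
The embedding $L^{3/2}\subset H^{-1/2}$ gives $\|P_{4k}B(z,z)\|\le Ck^{1/2}\mathcal D$. Write $\lambda=\rho/R\in(\frac12,2)$, so that $\rho=\lambda Tk^2$. Then (3.4) and the symbolic calculus give
$$
\mathcal LY=-\rho\,y\cdot\nabla Y+k^2\operatorname{Op}(r)z+O\big(T^Ck^{1/2}(1+\mathcal D)\big),
$$
where
$$
r=\lambda\big(TH_yq+TD_yq\,f(y)-qM+qE\big)-\nu|\eta|^2q,\qquad E=2\eta\eta^TM/|\eta|^2 .
$$
The transport term is antisymmetric. Put $G=\|Y\|^2$ and $G_0=k^{-3/2}$. On $\{G\le2G_0\}$ we obtain
$$
\mathcal LG\ge\Sigma+2k^2\operatorname{Re}\langle Y,\operatorname{Op}(r)z\rangle-C(1+\mathcal D).\tag{5.2}
$$
On this set the middle term is at least $-T^Ck^{1/4}\sqrt{\mathcal D}$. Hence, for every $y$,
$$
\mathcal LG\ge-T^Ck^{1/2}-C(1+\mathcal D)\qquad\text{on }\{G\le2G_0\}.\tag{5.3}
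$$

*Step 2: the sign of the symbol.* Suppose first that $y\in\mathcal U$. By Lemma 3.2 we have $f(y)=0$, $M^2=0$, $H_yM=0$ and $H_y(M^T\eta)=0$. On the support of $\zeta$ we have $|M^T\eta|\le1$, so $TH_y\zeta$ and $E$ are bounded there. Since $M$ has rank at most one, $ME=2|\eta|^{-2}(\eta\cdot M\eta)M$, which is a bounded scalar multiple of $M$. Finally, $-qM=K\zeta M$. Altogether,
$$
r=(\lambda K+\varsigma)\,\zeta M+O(K),
$$
where the scalar $\varsigma$ is bounded independently of $K$ and $T$.

Fix $K$ so large that $\lambda K+\varsigma\ge1$. Young's inequality then gives $\operatorname{Re}(qb,rb)\ge-C|b|^2$ for all $b\in\mathbb C^3$. The symbols are Lipschitz in $y$ with constant $T^C$, so this bound persists when $d(y)<R^{-\beta}$. By (5.1), for such $y$,
$$
k^2\operatorname{Re}\langle Y,\operatorname{Op}(r)z\rangle\ge-Ck^2\|z'\|^2\ge-C\mathcal D.\tag{5.4}
$$

*Step 3: the contribution of the noise.* Let $\Pi_p$ be the projection onto $p^\perp$. In Hilbert–Schmidt norm,
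$$
\sum_j\|\operatorname{Op}(q)e_j\|^2=\sum_p\int_{\mathbb T}|q(x,p/k)\Pi_p|^2dx .
$$
Let $y\in\mathcal U$. Since $\|\nabla y\|\ge c$ and $\|\nabla y\|_{L^\infty}\le C$, we have $|\nabla y|\ge c$ on a set of measure at least $c$. At each point of this set, $M=a\,\omega^T$ with $|\omega|=1$, $a\perp\omega$ and $cT\le|a|\le CT$.

Consider the $\eta$ with $2\le|\eta|\le3$, $|a\cdot\eta|\le\frac12$ and $|\omega\cdot\eta|\le1$. They include a box of dimensions $c\times c\times c/T$, and hence at least $ck^3/T$ of the points $p/k$. At these points $\zeta=1$ and $|q\Pi_p|\ge cT$. The sum is therefore at least $ck^3T$. By the Lipschitz bound, this too persists when $d(y)<R^{-\beta}$.

By line (B), $k^3\sigma_j^2\ge R^{-o(1)}$ for $k\le\kappa_j\le4k$. So (3.6) gives $\Sigma\ge T^{1/2}-\mathcal D$. Combining this with (5.2) and (5.4),
$$
\mathcal LG\ge T^{1/2}-C(1+\mathcal D)\qquad\text{if }G\le2G_0\text{ and }d(y)<R^{-\beta}.\tag{5.5}
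$$

*Step 4: truncation.* Take a smooth $h$ with $0\le h'\le1$, such that $h'=1$ on $[0,1]$ and $h'=0$ on $[2,\infty)$. Set $\Psi_R=G_0h(G/G_0)$. Then $|\Psi_R|+\Gamma(\Psi_R)\le C$ and
$$
\mathcal L\Psi_R=h'(G/G_0)\,\mathcal LG+h''(G/G_0)\,\Gamma(G)/G_0 .
$$
Where $G\ge G_0$, we have $\mathcal D\ge T^{-C}k^{1/2}$. There, $\mathcal D$ dominates both $T^{1/2}$ and the last term, which is $O(T^C)$. The proposition now follows from (5.3) and (5.5), with $\alpha=\delta/2$. ∎

## 6 Stationary states and their flux laws

### 6.1 Existence

*Proof of claim 1 of Theorem 1.1.* Take $A=-\nu\Delta Q_N+n^{-1}P_N$ and $n'=n$. Every mode of (3.1) is damped, so this system has a stationary solution $u^n$. By (3.2) and (3.11), both $\mathbf E\|u^n\|_{H^1}^2$ and $\mathbf E\exp(\|u^n\|^{\alpha'})$ are bounded uniformly in $n$.

We pass to the limit as in [FG95]. Since $|\langle B(u,u),e_j\rangle|\le C_j\|u\|^2$, each coordinate of $u^n$ is tight in $C(\mathbb R_+)$. The $H^1$ bound makes the high modes uniformly small. Hence $(u^n)$ is tight in $L^2_{\rm loc}(\mathbb R_+;H)\cap C(\mathbb R_+;\mathbb R^{\mathbb N})$.

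On this space, the time integral of the drift of each coordinate is continuous. The moment bounds give uniform integrability. Every limit point is therefore stationary and solves the martingale problem for (1.1). By Fatou's lemma it inherits (3.11), and hence satisfies (1.2). ∎

### 6.2 The four-fifths law

*Proof of claims 2 and 3.* Let $u$ be a stationary solution for any diagonal damping that dominates a multiple of $-\Delta$ at high wavenumbers. Itô's formula for $u_j^2$ gives
$$
\mathbf E\big[u_j\langle B(u,u),e_j\rangle\big]=\tfrac12\sigma_j^2-a_j\mathbf Eu_j^2.\tag{6.1}
$$
For (1.1), summing over $\kappa_j\le K\le N$ proves claim 2.

The rest is the Fourier form of the Kármán–Howarth relation; compare [BCPW19]. For a divergence-free $u\in H^1$, write $u_\omega=u\cdot\omega$. Then
$$
\int\big(u_\omega(x+\ell\omega)-u_\omega(x)\big)^3dx=3\int u_\omega^2(x)\big(u_\omega(x+\ell\omega)-u_\omega(x-\ell\omega)\big)dx .
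$$
With summation over $a,b,c$, the right-hand side equals
$$
6i\sum_p\overline{\widehat{u_au_b}(p)}\,\hat u_c(p)\,\omega_a\omega_b\omega_c\sin(\ell p\cdot\omega).
$$
The spherical average of $\omega_a\omega_b\omega_c\sin(\eta\cdot\omega)$ is $\partial_a\partial_b\partial_c(\sin|\eta|/|\eta|)$. Up to a multiple of $\eta_a\eta_b\eta_c$, this equals
$$
\tfrac1{15}g(|\eta|)\,(\delta_{ab}\eta_c+\delta_{ac}\eta_b+\delta_{bc}\eta_a),\qquad g(r)=15\Big(\frac1r\frac d{dr}\Big)^2\frac{\sin r}r .
$$
The terms containing $\eta_c$ drop out because $p\cdot\hat u(p)=0$. The spherical average of the cubed increment is therefore
$$
-\tfrac45\,\ell\sum_jg(\ell\kappa_j)\,u_j\langle B(u,u),e_j\rangle .
$$

We have $|1-g(r)|\le C\min(1,r^2)$ and $|g(r)|\le C\min(1,r^{-3})$. The series is thus absolutely bounded by $C_\ell\|u\|\,\|u\|_{L^4}^2\le C_\ell\|u\|^{3/2}\|u\|_{H^1}^{3/2}$, which is integrable by (1.2). Taking expectations and using (6.1), we get
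$$
\Big|\frac{S(\ell)}\ell+\frac45\varepsilon\Big|\le C\sum_j\sigma_j^2\min(1,\ell^2\kappa_j^2)+C\sum_ja_j\mathbf Eu_j^2\,\min\big(1,(\ell\kappa_j)^{-3}\big).\tag{6.2}
$$
For (1.1), only the modes with $\kappa_j>N$ enter the last sum, and $\sum a_j\mathbf Eu_j^2\le\varepsilon$. This proves (1.3). ∎

### 6.3 An inviscid limit

*Proof of Corollary 1.4.* Let $C_N\ge1$ be the bound on $\mathbf E\|u\|^2$ that Theorem 3.4 provides for $\nu=1$. Set $N_1=1$, and $\Lambda=\Lambda_0=1$ on $[0,1]$. Given $N_i$ and $\Lambda_{i-1}$, put
$$
\Lambda_i=(i+1)\Lambda_{i-1}N_i^2C_{N_i},\qquad\nu_i=1/\Lambda_i .
$$
Choose an integer $N_{i+1}\ge\max(4N_i,\Lambda_i/\kappa_1^2)$, and let $\Lambda=\Lambda_i$ on $(N_i,N_{i+1}]$.

The damping $a_j=\nu_i\Lambda(\kappa_j)\kappa_j^2$ is admissible for $N=N_i$ and $\nu=1$, at level $n=N_{i+1}$. Letting $n'\to\infty$ as in Section 6.1 gives a stationary solution with $\mathbf E\|u\|^2\le C_{N_i}$. Consequently,
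$$
\nu_i\mathbf E\|u\|^2\le\frac1{i+1},\qquad\sum_{\kappa_j\le N_i}a_j\mathbf Eu_j^2\le\frac1{i+1}.
$$
The last sum in (6.2) is then at most $(i+1)^{-1}+\varepsilon(\ell N_i)^{-3}$, and the claim follows. ∎
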